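\documentclass{amsart}

\usepackage[english]{babel}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{fullpage}

\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{theo}{Theorem}

\newcommand{\qbin}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}_q}
\newcommand{\ket}[1]{\ensuremath{|#1\rangle}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\Circ}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\PSL}{\mathrm{PSL}_2(\R)}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cro}{cr}

\begin{document}

\title{Rook placements in Young diagrams and the Schwarzian limit of the SYK model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Give a chord diagram with $n$ chords a weight $q$ per crossing, and measure the distance
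between two points of the circle by the number of chords that separate them. We prove that
when $1-q$ is of order $n^{-1/2}$, the scaling limit of this random metric is the Schwarzian
field theory, a measure on circle diffeomorphisms modulo M\"obius maps. The same holds for a
uniform diagram with a prescribed number of crossings of order $n^{3/2}$. The proof is phrased in terms of
the rook placements attached to the relation $\hat D\hat E-q\hat E\hat D=1-q$. We deduce the
Schwarzian limit of the Sachdev-Ye-Kitaev model, predicted by Kitaev and by Maldacena and
Stanford, for $N$ fermions and interactions of order $p$ with $N^{12/25}\ll p\ll N^{1/2}$. At
low temperature, the partition function and the Euclidean correlation functions, crossed or
not, converge in probability to those of the Schwarzian theory.
\end{abstract}

\maketitle

\section{Introduction}

The Schwarzian field theory was introduced in physics as a formal integral over the
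diffeomorphisms of a circle. Bauerschmidt, Losev and Wildemann \cite{BLW}, following a plan of
Belokurov and Shavgulidze \cite{BS}, have recently constructed it as a measure. We recall the
construction. Fix $T>0$, put $\Circ=\R/T\Z$, and let $\PSL$ act on the projective line
$\R/\pi\Z$.

\begin{definition}\label{defsch}
Let $b$ be a standard Brownian bridge on $[0,T]$, and let $\Theta$ be an independent uniform
point of $\R/\pi\Z$. Define a diffeomorphism $\alpha:\Circ\to\R/\pi\Z$ by
\[ \alpha(t)=\Theta+\pi\,\frac{\int_0^t e^{b(u)}du}{\int_0^T e^{b(u)}du}. \]
The measure $\widetilde{\mathcal M}_T$ is the law of $\alpha$ weighted by
$\exp\big(2\int_0^T\alpha'(t)^2dt\big)$.
\end{definition}

In the notation of \cite{BLW} we have $\alpha(t)=\pi\varphi(t/T)$ and $\sigma^2=T$. It is proved
there that $\widetilde{\mathcal M}_T$ is invariant under $\alpha\mapsto g\circ\alpha$ for
$g\in\PSL$, and that its quotient is finite. In other words there is a finite measure
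$\mathcal M_T$ on the orbits such that
\begin{equation}\label{quot}
\int F\,d\widetilde{\mathcal M}_T=\int\Big(\int_{\PSL}F(g\circ\alpha)\,dg\Big)\,d\mathcal M_T
\end{equation}
for continuous $F\geq0$, where $dg$ is a Haar measure. We write $\E_T$ for the expectation
under $\mathcal M_T$, normalized to have mass one. The basic observable is
\[ Y(s,t)=\frac{|\sin(\alpha(t)-\alpha(s))|}{2\sqrt{\alpha'(s)\alpha'(t)}}. \]
This function depends only on the orbit of $\alpha$, and it determines the orbit.

\bigskip

The interest of this measure comes from a prediction of Kitaev \cite{Ki} and of Maldacena and
Stanford \cite{MS}: it should describe a random matrix model, the Sachdev-Ye-Kitaev (SYK) model,
at low temperature. To our knowledge this had not been proved, and no discrete model was
rigorously known to converge to $\mathcal M_T$. The physics literature does offer a candidate.
When the order of the interaction is close to the square root of the number of fermions, the
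moments of the SYK model are sums over chord diagrams \cite{ES,Cot,BINT}, and Lin \cite{Li}
argued that numbers of chords become hyperbolic lengths in the limit.

\begin{definition}
A chord diagram $\omega$ is a perfect matching of the points $1,\dots,2n$, placed in this order
on a circle, and $\cro(\omega)$ is its number of crossings. The gap $j\in\Z/2n\Z$ is the arc
between the points $j$ and $j+1$. The distance $d(i,j)$ is the number of chords that separate
gap $i$ from gap $j$. We extend $d$ to real arguments by bilinear interpolation, and for
$q=e^{-\lambda}\in(0,1)$ we put
\[ Y_n(s,t)=\lambda\,q^{-d(2ns/T,\,2nt/T)/2},\qquad s,t\in\Circ. \]
\end{definition}

Related objects appear in the work of Josuat-Verg\`es \cite{JV}. To enumerate permutations, he
passes to two operators such that $\hat D\hat E-q\hat E\hat D$ is a scalar, and describes the
powers of $\hat D+\hat E$ by rook placements in Young diagrams. He then reduces everything to
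the placements with a rook in each row, which obey a generalized Touchard-Riordan formula.

We use these objects probabilistically. Cutting the circle at a gap turns a chord diagram into
a rook placement, whose shape records the distances from this gap. The two ends of the shape
are weighted by the generating function of \cite{JV}, and we show that it converges to the
Hartman-Watson function, which also governs the integral $\int e^b$ in Definition \ref{defsch}.
All the other distances are read from the numbers of rooks in rectangles. Given the shape, these
numbers obey a law of large numbers, and this law is a form of Ptolemy's relation in the
hyperbolic plane. We obtain:

\begin{theorem}\label{main}
Choose a diagram with $n$ chords with probability proportional to $q^{\cro(\omega)}$. If
$n\to\infty$ and $2n\lambda^2\to T$, then $Y_n$ converges in law to $Y$ in $C(\Circ^2)$.
Moreover, for $\Delta_1,\dots,\Delta_r>0$ and $s_a\neq t_a$,
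\[ \E\prod_{a=1}^rY_n(s_a,t_a)^{-2\Delta_a}\longrightarrow
   \E_T\prod_{a=1}^rY(s_a,t_a)^{-2\Delta_a}<\infty, \]
locally uniformly in the parameters $s_a,t_a,\Delta_a$.
\end{theorem}

We turn to the SYK model. Let $N$ be even, let $\gamma_1,\dots,\gamma_N$ be Hermitian matrices
with $\gamma_i\gamma_j+\gamma_j\gamma_i=2\delta_{ij}$, and let $\tr$ be the normalized trace.
For even $p$, an \emph{SYK matrix of order $p$} is
\[ \binom Np^{-1/2}\sum_{I=\{i_1<\dots<i_p\}}g_I\gamma_I,\qquad
   \gamma_I=\mathrm i^{p/2}\gamma_{i_1}\cdots\gamma_{i_p}, \]
where the $g_I$ are independent standard Gaussian variables. Let $H,O_1,\dots,O_r$ be
independent SYK matrices of orders $p,p_1,\dots,p_r$. Fix times
$0=\tau_1<\dots<\tau_{2r}<\tau_{2r+1}=T$ and any word $a_1\cdots a_{2r}$ that contains each of
$1,\dots,r$ twice. Let $s_a$ and $t_a$ be the two times $\tau_l$ such that $a_l=a$. Put
\[ \lambda=\frac{2p^2}N,\qquad \beta=\frac{\sqrt{1-e^{-\lambda}}}{2\lambda^2},\qquad
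   \mathcal Z=\tr e^{-\beta TH},\qquad
   \mathcal G=\tr\prod_{l=1}^{2r}\Big(O_{a_l}\,e^{-\beta(\tau_{l+1}-\tau_l)H}\Big). \]

\begin{theorem}\label{syk}
Suppose that $N\to\infty$, $p/N^{12/25}\to\infty$, $p/N^{1/2}\to0$, and
$p_a/p\to\Delta_a\in(0,\infty)$. Then, in probability,
\[ \lambda^{-3/2}\,e^{\frac{\pi^2}{2\lambda}-\frac T{\lambda^2}}\,\mathcal Z\longrightarrow
   4\pi\,T^{-3/2}e^{2\pi^2/T} \]
and
\[ \lambda^{-2(p_1+\dots+p_r)/p}\;\frac{\mathcal G}{\mathcal Z}\longrightarrow
   \E_T\prod_{a=1}^r\left(\frac{4\,\alpha'(s_a)\,\alpha'(t_a)}
   {\sin^2(\alpha(t_a)-\alpha(s_a))}\right)^{\Delta_a}. \]
\end{theorem}

This is a single limit, it holds without averaging over the disorder, and the pairs
$\{s_a,t_a\}$ may cross in any way. The factor $T^{-3/2}e^{2\pi^2/T}$ is the Schwarzian
partition function of Stanford and Witten \cite{SW}. We have not tried to optimize the exponent
$12/25$. The prediction is also made for fixed $p\geq4$, and our method does not reach that
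case.

\bigskip

Theorem \ref{main} also has a version in which no weight appears.

\begin{theorem}\label{micro}
Choose a diagram uniformly among those with $n$ chords and exactly $M$ crossings, and put
$q=M/(M+n)$. If $n\to\infty$ and $2n^3/M^2\to T$, then $Y_n$ converges in law to $Y$ in
$C(\Circ^2)$.
\end{theorem}

This model was studied by Acan and Pittel \cite{AP}, for $M$ up to order $n\log n$. See
\cite{FN} for the number of crossings of an unconstrained diagram.

\bigskip

Let us compare these statements with earlier work. The scaling is the ``triple scaling'' of
Cotler et al.\ \cite{Cot}, who found the Schwarzian density of states. Berkooz, Narayan and
Sim\'on \cite{BNS}, and Berkooz, Isachenkov, Narovlansky and Torrents \cite{BINT}, computed two-
and four-point functions for $N=\infty$ and fixed $\lambda$. Letting $\lambda\to0$ afterwards,
they matched them with the Schwarzian formulas of \cite{MTV}. These are computations of physics,
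which compare formulas for particular correlators. The rigorous limit theorems of Erd\H os and
Schr\"oder \cite{ES}, Feng, Tian and Wei \cite{FTW}, and Pluma and Speicher \cite{PS} rest on
moments of fixed order. For $p\ll N^{1/2}$ they give a Gaussian law, in which the Schwarzian
regime is not visible.

On the continuous side, Bagrets, Altland and Kamenev \cite{BAK} formally reduced the Schwarzian
theory to Brownian motion in an exponential potential, and Losev \cite{Lo} rigorously computed
the correlators of $\mathcal M_T$ for non-crossing pairs. Our Proposition \ref{ident} is a
pathwise form of this reduction. The same potential is known to arise from the matrix Ansatz and
from $q$-weighted Motzkin paths with free ends \cite{BL,BKW}, and Proposition \ref{shape} is the
analogue for pinned ends. What is new here is the convergence of the whole metric to
$\mathcal M_T$, which gives all the crossed correlators at once, and its transfer to the matrix
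model at finite $N$.

\bigskip

The plan is the following. Section \ref{sec2} encodes chord diagrams by rook placements, and
Section \ref{sec3} gives the asymptotics of their generating functions. In Section \ref{sec4} we
find the limit of the shape and of the rooks inside it. In Section \ref{sec5} we identify this
limit and prove Theorem \ref{main}. Theorem \ref{syk} is proved in Section \ref{sec6}, and
Theorem \ref{micro} in an appendix.

\section*{Notations and conventions}

We always have $q=e^{-\lambda}$ and $\lambda\to0$. The letters $c$ and $C$ denote positive
constants, and $g_t$ is the centered Gaussian density of variance $t$. On any time interval,
$\W$ is the ($\sigma$-finite) law of a standard Brownian motion whose starting point is
distributed according to Lebesgue measure. We write
\[ (z;q)_h=\prod_{j=0}^{h-1}(1-zq^j),\qquad (z)_\infty=(z;q)_\infty,\qquad \Pi=(q)_\infty,
   \qquad \Gamma_q(z)=\frac{\Pi\,(1-q)^{1-z}}{(q^z)_\infty}. \]

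\begin{prop}\cite{GR,Is}\label{herm}
As $\lambda\to0$, we have $\Pi\sim\sqrt{2\pi/\lambda}\;e^{-\pi^2/6\lambda}$, and
$\Gamma_q(z)\to\Gamma(z)$ for $\operatorname{Re}z>0$. Define the $q$-Hermite polynomials by
$P_{-1}=0$, $P_0=1$ and $2\cos\theta\,P_h(\theta)=P_{h+1}(\theta)+(1-q^h)P_{h-1}(\theta)$. Put
$w(\theta)=\frac\Pi{2\pi}|(e^{2\mathrm i\theta})_\infty|^2$. Then
$\int_0^\pi P_hP_{h'}w\,d\theta=(q;q)_h\delta_{hh'}$, and for $0<z<1$,
\[ \sum_{h\geq0}\frac{P_h(\theta)z^h}{(q;q)_h}=\frac1{|(ze^{\mathrm i\theta})_\infty|^2},\qquad
   \sum_{h\geq0}\frac{P_h(\theta)P_h(\theta')z^h}{(q;q)_h}
   =\frac{(z^2)_\infty}{|(ze^{\mathrm i(\theta+\theta')})_\infty
   (ze^{\mathrm i(\theta-\theta')})_\infty|^2}, \]
uniformly in $\theta$ and $\theta'$.
\end{prop}

The continuous counterparts of $P_h$ and $w$ are $f_k(x)=2K_{2\mathrm ik}(2e^{-x/2})$, where $K$
is the modified Bessel function, and $\rho(k)=\pi^{-2}k\sinh(2\pi k)$. For $t>0$ we define the
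continuous functions
\[ \psi_t(x)=\int_0^\infty e^{-tk^2/2}f_k(x)\rho(k)\,dk,\qquad
   Z(t)=\int_0^\infty e^{-tk^2/2}\rho(k)\,dk
   =\frac1{2\pi^2}\Big(\frac{2\pi}t\Big)^{3/2}e^{2\pi^2/t}. \]

\begin{prop}\cite{MY,Ya,Yo}\label{bessel}
\begin{enumerate}
\item[(i)] The map $F\mapsto\int Ff_k\,dx$ is unitary from $L^2(\R)$ onto
$L^2(\R_+,\rho(k)dk)$. It turns the operator $\frac12(-\partial_x^2+e^{-x})$ into multiplication
by $k^2/2$.
\item[(ii)] For $a>0$, we have $\int_\R e^{-ax}\psi_t(x)\,dx
=\int_0^\infty e^{-tk^2/2}|\Gamma(a+\mathrm ik)|^2\rho(k)\,dk$.
\item[(iii)] If $\phi$ is a Brownian motion started at $\phi_0$, then the pair
$\big(\int_0^te^{\phi},\phi(t)\big)$ has at the point $(u,\phi_1)$ the density
\[ \frac1u\exp\Big(-\frac{2(e^{\phi_0}+e^{\phi_1})}u\Big)\,
   \psi_t\Big(\log\frac{u^2}{4e^{\phi_0+\phi_1}}\Big). \]
In particular $\psi_t\geq0$.
\end{enumerate}
\end{prop}

\begin{proof} These facts are classical, and we only explain the normalizations. With the
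variable $y=2e^{-x/2}$, (i) is the Kontorovich-Lebedev theorem and (ii) is the Mellin transform
of $K_{2\mathrm ik}$. Yor's formula states that for a Brownian motion $B$ started at $0$, the
pair $(\int_0^te^{2B},B(t))$ has density $u^{-1}e^{-(1+e^{2x})/2u}\,\vartheta(e^x/u,t)$ at
$(u,x)$, where the Hartman-Watson function is
\[ \vartheta(y,t)=\frac{y\,e^{\pi^2/2t}}{\sqrt{2\pi^3t}}\int_0^\infty
   e^{-v^2/2t-y\cosh v}\sinh v\,\sin\frac{\pi v}t\,dv. \]
Insert $\nu K_{\mathrm i\nu}(y)=y\int_0^\infty e^{-y\cosh v}\sinh v\sin(\nu v)\,dv$ in the
definition of $\psi_t$ and integrate over $k$. This gives
$\psi_t(x)=\frac12\vartheta(2e^{-x/2},t/4)$, and (iii) follows with
$\phi(t)=\phi_0+2B(t/4)$.
\end{proof}

\section{From chord diagrams to rook placements}\label{sec2}

In this section we recall from \cite{JV} the encoding that we need. Read the points
$1,\dots,2n$ of a chord diagram, and draw an East step for each point that opens a chord and a
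South step for each point that closes one. This path bounds a Young diagram, whose columns and
rows are labelled by the opening and the closing points. For each chord $i<j$, put a rook in
column $i$ and row $j$.

The \emph{shape} is equivalent to the Dyck path $h_j=d(0,j)$, $0\leq j\leq2n$, whose down steps
are the closing points. For $i\leq j$, let $R(i,j)$ be the number of rooks in the rectangle
formed by the columns with label at most $i$ and the rows with label greater than $j$. Exactly
$h_i-R(i,j)$ chords open at or before $i$ and close in $(i,j]$, and exactly $h_j-R(i,j)$ chords
open in $(i,j]$ and close after $j$. Hence
\begin{equation}\label{dR}
d(i,j)=h_i+h_j-2R(i,j).
\end{equation}
If $i<j$ is a chord, let $c_j$ be the number of chords that open in $(i,j)$ and close after $j$.
In the terminology of \cite{JV}, this is the number of crosses in row $j$.

\begin{definition}
The weight of a path with steps $\pm1$ is the product of $1-q^h$ over its down steps, where $h$
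is the height at which the step starts. A path that takes a negative value has weight $0$. We
denote by $\Psi_m(h)$ the total weight of the paths of $m$ steps from $0$ to $h$.
\end{definition}

\begin{prop}\label{hist}
We have $\sum_\omega q^{\cro(\omega)}=(1-q)^{-n}\Psi_{2n}(0)$. For the random diagram of Theorem
\ref{main}, the probability of a shape is its weight divided by $\Psi_{2n}(0)$. Given the shape,
the $c_j$ are independent, and $\PP(c_j=l)$ is proportional to $q^l$ for $0\leq l<h_{j-1}$.
\end{prop}

\begin{proof} At a closing point $j$ there are $h_{j-1}$ open chords. List them from the most
recent to the oldest, starting from rank $0$. Then $c_j$ is the rank of the one which is closed.
So the diagrams of a given shape correspond bijectively to the choices of
$c_j\in\{0,\dots,h_{j-1}-1\}$. We have $\cro(\omega)=\sum_jc_j$, and summing over $c_j$ gives
the factor $(1-q^{h_{j-1}})/(1-q)$.
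\end{proof}

\begin{prop}\label{psi}
We have
\begin{equation}\label{intpsi}
\Psi_m(h)=\frac1{(q;q)_h}\int_0^\pi(2\cos\theta)^mP_h(\theta)\,w(\theta)\,d\theta.
\end{equation}
The total weight of the paths of $m$ steps from $h$ to $0$ is $(q;q)_h\Psi_m(h)$.
\end{prop}

\begin{proof} The operators $\hat E\ket h=\ket{h+1}$ and $\hat D\ket h=(1-q^h)\ket{h-1}$ satisfy
$\hat D\hat E-q\hat E\hat D=1-q$, and $(\hat D+\hat E)^m\ket0=\sum_h\Psi_m(h)\ket h$. If we
identify $\ket h$ with $P_h$, then $\hat D+\hat E$ is multiplication by $2\cos\theta$. So
(\ref{intpsi}) follows from orthogonality. A path from $h$ to $0$ has one more down step than up
step between the heights $l$ and $l-1$ if $1\leq l\leq h$, and equally many if $l>h$. Reversing
it therefore divides its weight by $(q;q)_h$.
\end{proof}

\noindent{\it Remark:} With $h=m-2j$, the number $\Psi_m(h)$ is the generating function
$T_{0,j,m}(1-q,q)$ of \cite{JV}, where it is shown to equal
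\[ \sum_{i=0}^j(-1)^iq^{i(i+1)/2}\qbin{h+i}i
   \left(\binom m{j-i}-\binom m{j-i-1}\right). \]
In our regime this alternating sum is exponentially smaller than its largest terms, which is why
we work with its integral form.

\section{Asymptotic enumeration of rook placements}\label{sec3}

The paths that matter have of order $\lambda^{-2}$ steps, and stay at heights where $q^h$ is of
order $\lambda^2$. We therefore put
\[ x_h=\lambda h+2\log\lambda,\qquad\hbox{so that}\quad q^h=\lambda^2e^{-x_h},\qquad\hbox{and}
   \qquad \nu_m=\sum_{h\geq0}\frac{\Psi_m(h)}{2^m\lambda\Pi}\,\delta_{x_h}. \]

\begin{lem}\label{weight}
Write $w(\lambda k)=\lambda^2\Pi^3\rho_q(k)$. Then $0\leq\rho_q\leq\rho$, and $\rho_q\to\rho$
pointwise. For $m\geq1$ we have
\begin{equation}\label{absbound}
\int_0^\pi|2\cos\theta|^mw(\theta)\,d\theta\leq2^{m+1}\lambda^3\Pi^3Z(m\lambda^2),
\end{equation}
and if $2n\lambda^2\to T$, then
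\begin{equation}\label{part}
\Psi_{2n}(0)\sim2\cdot4^n\lambda^3\Pi^3Z(T).
\end{equation}
\end{lem}

\begin{proof} From $|1-q^je^{2\mathrm i\theta}|^2=(1-q^j)^2+4q^j\sin^2\theta$ we get
\[ \rho_q(k)=\frac{2\sin^2(\lambda k)}{\pi\lambda^2}\prod_{j\geq1}
   \Big(1+\frac{\sin^2(\lambda k)}{\sinh^2(\lambda j/2)}\Big),\qquad\hbox{whereas}\qquad
   \rho(k)=\frac{2k^2}\pi\prod_{j\geq1}\Big(1+\frac{4k^2}{j^2}\Big). \]
Each factor on the left is bounded by the corresponding factor on the right and converges to it.
This proves the first claim. Since $w(\pi-\theta)=w(\theta)$, the integral in (\ref{absbound})
equals
\[ 2^{m+1}\lambda^3\Pi^3\int_0^{\pi/2\lambda}\cos^m(\lambda k)\,\rho_q(k)\,dk. \]
The inequality $\cos\theta\leq e^{-\theta^2/2}$ on $[0,\pi/2]$ gives (\ref{absbound}), and then
(\ref{part}) by dominated convergence.
\end{proof}

\begin{prop}\label{ends}
If $m\lambda^2\to t>0$, then $\nu_m$ converges vaguely to $\psi_t(x)\,dx$.
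\end{prop}

\begin{proof} Let $a>0$. By (\ref{intpsi}) and Proposition \ref{herm},
\[ \int e^{-ax}\,d\nu_m=\frac{\lambda^{-2a-1}}\Pi\int_0^\pi
   \frac{\cos^m\theta\;w(\theta)}{|(q^ae^{\mathrm i\theta})_\infty|^2}\,d\theta. \]
For $\theta\geq\pi/2$ the denominator is at least $1$. By (\ref{absbound}), this range
contributes $O(\lambda^{2-2a}\Pi^2)=o(1)$. With $\theta=\lambda k$, the other range contributes
\[ \Big(\frac{1-q}\lambda\Big)^{2a-2}\int_0^{\pi/2\lambda}\cos^m(\lambda k)\,
   |\Gamma_q(a+\mathrm ik)|^2\rho_q(k)\,dk. \]
The definition of $\Gamma_q$ shows that $|\Gamma_q(a+\mathrm ik)|\leq\Gamma_q(a)=O(1)$. By
dominated convergence and Proposition \ref{bessel}(ii), the limit is $\int e^{-ax}\psi_t(x)dx$.
This holds for all $a>0$, so the continuity theorem for Laplace transforms shows that
$e^{-x}\nu_m$ converges weakly to $e^{-x}\psi_t(x)dx$.
\end{proof}

From here to the end of Section \ref{sec5}, we work under the assumptions of Theorem \ref{main}.

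\begin{prop}\label{moments}
For $a,\eps>0$, the expectation $\E\,Y_n(s,t)^{-2a}$ is bounded, uniformly in $n$ and in the
points $s,t\in\Circ$ at distance at least $\eps$.
\end{prop}

\begin{proof} The law of the diagram is invariant under rotation, and rounding the arguments of
$d$ changes $Y_n$ by a factor $1+O(\lambda)$. So it is enough to show that
$\E\,q^{ah_j}=O(\lambda^{2a})$ when $j\lambda^2$ and $(2n-j)\lambda^2$ are bounded below. By
Propositions \ref{hist}, \ref{psi} and \ref{herm},
\[ \E\,q^{ah_j}=\frac1{\Psi_{2n}(0)}\int_0^\pi\!\!\int_0^\pi
   \frac{(2\cos\theta)^j(2\cos\theta')^{2n-j}\,(q^{2a})_\infty}
   {|(q^ae^{\mathrm i(\theta+\theta')})_\infty(q^ae^{\mathrm i(\theta-\theta')})_\infty|^2}
   \,w(\theta)w(\theta')\,d\theta\,d\theta'. \]
The denominator is at least $(q^a)_\infty^4$, and
\[ \frac{(q^{2a})_\infty}{(q^a)_\infty^4}
   =\frac{\Gamma_q(a)^4}{\Gamma_q(2a)}\,\frac{(1-q)^{2a-3}}{\Pi^3}=O(\lambda^{2a-3}\Pi^{-3}). \]
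We conclude by applying (\ref{absbound}) to both integrals, and (\ref{part}) to $\Psi_{2n}(0)$.
\end{proof}

\section{Rook placements and Brownian motion}\label{sec4}

We first find the limit of the shape, and then show that the shape asymptotically determines the
whole metric. Fix $0<\eps<T/2$ and put $J=[\eps,T-\eps]$ and $m=\lfloor2n\eps/T\rfloor$. The
rescaled shape is
\[ X_n(t)=2\log Y_n(0,t). \]
It is the piecewise linear function with value $x_{h_j}$ at time $jT/2n$. Up to one step at each
end, the interval $J$ corresponds to the indices $m\leq j\leq2n-m$.

\begin{definition}
The measure $\Q_\eps$ on $C(J)$ is
\[ \Q_\eps(dX)=\frac1{Z(T)}\,\psi_\eps(X(\eps))\,
   \exp\Big(-\frac12\int_Je^{-X}\Big)\,\psi_\eps(X(T-\eps))\;\W(dX). \]
\end{definition}

By the Feynman-Kac formula and Proposition \ref{bessel}(i), the mass of $\Q_\eps$ is
\[ \frac1{Z(T)}\int_0^\infty e^{-\eps k^2/2}\,e^{-(T-2\eps)k^2/2}\,e^{-\eps k^2/2}\rho(k)\,dk=1. \]

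\begin{lem}\label{riemann}
Fix $L>0$. Uniformly over the paths with $|X_n|\leq L$ on $J$, and over
$m\leq i\leq j\leq2n-m$,
\[ \sum_{\substack{i<l\leq j\\ h_l<h_{l-1}}}q^{h_{l-1}}
   =\frac12\int_{iT/2n}^{jT/2n}e^{-X_n(t)}\,dt+o(1). \]
\end{lem}

\begin{proof} Call $\max(h_{l-1},h_l)$ the level of step $l$. Since $q^h=\lambda^2e^{-x_h}$ and
$\lambda^2\sim T/2n$, the sum of $q^{\mathrm{level}}$ over all the steps in $(i,j]$ is
$\int e^{-X_n}+o(1)$. At a given level, up and down steps alternate. So the contributions of the
up steps and of the down steps differ by at most the sum of $q^h$ over the visited levels. This
sum is $O(\lambda^2)/(1-q)=O(\lambda)$.
\end{proof}

\begin{prop}\label{shape}
The restriction of $X_n$ to $J$ converges in law to $\Q_\eps$.
\end{prop}

\begin{proof} Let $F$ be bounded and continuous on $C(J)$, and let $\chi$ be continuous with
compact support on $\R$. Cut the Dyck path at the times $m$ and $2n-m$, where its heights are $h$
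and $h'$. Let $S$ be a simple random walk of $2n-2m$ steps from $h$, with last value
$S_{\mathrm{end}}$, and write $F(S)$ for the value of $F$ on the rescaled walk. By Propositions
\ref{hist} and \ref{psi} and by (\ref{part}), the expectation of $F(X_n)\chi(x_h)\chi(x_{h'})$ is
\[ \frac{1+o(1)}{Z(T)}\sum_{h,h'}\nu_m\{x_h\}\,\nu_m\{x_{h'}\}\,\chi(x_h)\chi(x_{h'})\,
   \frac{(q;q)_{h'}}\Pi\cdot\frac{\PP(S_{\mathrm{end}}=h')}{2\lambda}\cdot
   \E\big[F(S)\,\mathrm{weight}(S)\,\big|\,S_{\mathrm{end}}=h'\big]. \]
Only heights with the parity of $m$ contribute. Suppose that $x_h\to x$ and $x_{h'}\to x'$, and
consider the last three factors.
\begin{itemize}
\item The first is $1/(q^{h'+1})_\infty=1+O(\lambda)$.
\item The second tends to $g_{T-2\eps}(x'-x)$, by the de Moivre-Laplace theorem.
\item The rescaled conditioned walk converges to the Brownian bridge $X$ from $x$ to $x'$
\cite[\S24]{Bi}. Its weight lies in $[0,1]$, and by Lemma \ref{riemann} it equals
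$\exp(-\frac12\int_Je^{-X_n})+o(1)$ uniformly on bounded sets of rescaled paths. So the third
factor tends to $\E[F(X)\exp(-\frac12\int_Je^{-X})]$.
\end{itemize}
These limits are continuous in $(x,x')$ and hold along all such sequences, so they are locally
uniform. By Proposition \ref{ends}, the sum above converges to
$\int F(X)\chi(X(\eps))\chi(X(T-\eps))\,d\Q_\eps$. As $\Q_\eps$ has mass one, the case $F=1$
shows that the two endpoints are tight. We may therefore let $\chi$ increase to $1$.
\end{proof}

For $X\in C(J)$ and $s,t\in J$, define
\[ \Phi(X)(s,t)=\frac12\,e^{(X(s)+X(t))/2}\,\Big|\int_s^te^{-X(u)}\,du\Big|. \]
The map $\Phi$ is continuous from $C(J)$ to $C(J^2)$.

\begin{prop}\label{rect}
Fix $L>0$. Conditionally on the shape, $\sup_{J^2}|Y_n-\Phi(X_n)|$ tends to $0$ in probability,
uniformly over the shapes with $|X_n|\leq L$ on $J$.
\end{prop}

\begin{proof} Fix such a shape and $m\leq i\leq j\leq2n-m$. We place the rooks row by row and
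follow $y_l=q^{R(i,l)}$ for $i\leq l\leq j$. It starts from $y_i=q^{h_i}=O(\lambda^2)$, and it
does not change at opening points.

Let $l$ be a closing point and $h=h_{l-1}$. The chords counted by $R(i,l-1)$ are the oldest open
ones. One of them is closed if and only if $c_l\geq h-R(i,l-1)$. By Proposition \ref{hist}, the
probability of this event given the previous rows is
\[ \frac{q^{h-R(i,l-1)}-q^h}{1-q^h}=\frac{q^h}{1-q^h}\cdot\frac{1-y_{l-1}}{y_{l-1}}. \]
In this case $y_l-y_{l-1}=\eta\,y_{l-1}$, where $\eta=q^{-1}-1\sim\lambda$, and otherwise
$y_l=y_{l-1}$. Put $a_l=\eta q^h/(1-q^h)$ at closing points and $a_l=0$ at opening points. Given
the previous rows,
\[ y_l-y_{l-1}\quad\hbox{has mean }\ a_l(1-y_{l-1})\quad
   \hbox{and second moment }\ \eta\,a_l\,y_{l-1}(1-y_{l-1}). \]
Let $A=\sum_{i<l\leq j}a_l$. By Lemma \ref{riemann} we have
$A/\lambda=\frac12\int_{iT/2n}^{jT/2n}e^{-X_n}+o(1)$. In particular $A=O(\lambda)$ and
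$\E\,y_l\leq y_i+A=O(\lambda)$. Now
\[ y_j=y_i+A-\sum_{i<l\leq j}a_ly_{l-1}+\mathcal N, \]
where $\mathcal N$ is a sum of martingale differences. The sum over $l$ is nonnegative with mean
$O(\lambda^2)$, and $\E\,\mathcal N^2\leq\eta\sum_la_l\,\E\,y_{l-1}=O(\lambda^3)$. Hence
$\E|y_j-A|=O(\lambda^{3/2})$, and
\begin{equation}\label{lln}
\frac{q^{R(i,j)}}\lambda-\frac12\int_{iT/2n}^{jT/2n}e^{-X_n}\longrightarrow0
\qquad\hbox{in probability.}
\end{equation}

The first term of (\ref{lln}) is positive and increases with the interval $[i,j]$. The second is
Lipschitz in its endpoints, with a constant that depends only on $L$. Applying (\ref{lln}) to
the pairs of points of a fine finite grid, we see that it holds for the supremum over $i\leq j$.
Finally, (\ref{dR}) gives
\[ \lambda\,q^{-d(i,j)/2}=e^{(x_{h_i}+x_{h_j})/2}\;\frac{q^{R(i,j)}}\lambda, \]
and the result follows.
\end{proof}

\section{Identification of the limit}\label{sec5}

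In this section we show that the Schwarzian measure, seen from the point $0$, is $\Q_\eps$. For
a continuous path $\xi$ and for $0<\alpha<\pi$, $y\in\R$, put
\[ V_t(\xi)=\exp\Big(2\int_0^te^{2\xi}\Big),\qquad
   U(\alpha,y)=\sin\alpha\;\exp(-2e^y\cot\alpha). \]
The first lemma is a version of the change of variables used in \cite{BS,BLW}.

\begin{lem}\label{girs}
Let $\xi$ be a Brownian motion started at $\xi_0$, let $0<\alpha_0<\pi$, and let
$\alpha(t)=\alpha_0+\int_0^te^\xi$. As long as $\alpha<\pi$, put $\phi=\xi-2\log\sin\alpha$, so
that $(-\cot\alpha)'=e^\phi$. If the law of $\xi$ is weighted by
\[ \mathbf 1_{\alpha(t)<\pi}\;V_t(\xi)\;\frac{U(\alpha_0,\xi_0)}{U(\alpha(t),\xi(t))}, \]
then $\phi$ is a Brownian motion on $[0,t]$.
\end{lem}

\begin{proof} We have $d\phi=d\xi-\mu\,dt$ with $\mu=2e^\xi\cot\alpha$. It\^o's formula gives
\[ d\mu=\mu\,d\xi+\tfrac12\mu\,dt-\frac{2e^{2\xi}}{\sin^2\alpha}\,dt, \]
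and $\frac12\mu\,dt=d\log\sin\alpha$. Therefore
\[ \mu\,d\xi-\tfrac12\mu^2dt=d\mu-d\log\sin\alpha+2e^{2\xi}dt=-d\log U(\alpha,\xi)+d\log V. \]
So the weight is the Girsanov density that removes the drift of $\phi$. Stop at the first time
$\tau_L$ when $|\phi|\geq L$. Before $\tau_L\wedge t$, the function $\cot\alpha$ is bounded, hence
so are $\xi$ and $\mu$, and Girsanov's theorem applies. As $L\to\infty$, the event
$\{\tau_L>t\}$ increases to $\{\alpha(t)<\pi\}$, while for a Brownian motion $\phi$ its
probability increases to $1$. We conclude by monotone convergence.
\end{proof}

\begin{lem}\label{kernel}
Let $\xi$ be a Brownian motion started at $\xi_0$, weighted by $V_t(\xi)$. For $0<\delta<\pi$,
the pair $(\int_0^te^\xi,\xi(t))$ has at $(\delta,\xi_1)$ the density
\[ \mathcal K_t(\delta;\xi_0,\xi_1)=\frac1{\sin\delta}
   \exp\big(-2(e^{\xi_0}+e^{\xi_1})\cot\delta\big)\,
   \psi_t\Big(\log\frac{\sin^2\delta}{4e^{\xi_0+\xi_1}}\Big). \]
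\end{lem}

\begin{proof} Fix a small $\alpha_0>0$, take $\delta<\pi-\alpha_0$, and put
$\alpha_1=\alpha_0+\delta$. We apply Lemma \ref{girs} and Proposition \ref{bessel}(iii), with
\[ u=\cot\alpha_0-\cot\alpha_1=\frac{\sin\delta}{\sin\alpha_0\sin\alpha_1},\qquad
   e^{\phi_i}=\frac{e^{\xi_i}}{\sin^2\alpha_i},\qquad
   du\,d\phi_1=\frac{d\delta\,d\xi_1}{\sin^2\alpha_1}. \]
The argument of $\psi_t$ is then the announced one. Moreover
\[ e^{\phi_0}/u=e^{\xi_0}(\cot\delta+\cot\alpha_0),\qquad
   e^{\phi_1}/u=e^{\xi_1}(\cot\delta-\cot\alpha_1). \]
After multiplication by $U(\alpha_1,\xi_1)/U(\alpha_0,\xi_0)$, the terms in $\cot\alpha_0$ and
$\cot\alpha_1$ cancel, and the prefactor becomes $1/\sin\delta$.
\end{proof}

\begin{prop}\label{ident}
Under $\E_T$, the process $X(t)=2\log Y(0,t)$, $t\in J$, has law $\Q_\eps$. Moreover
$Y=\Phi(X)$ on $J^2$.
\end{prop}

\begin{proof} The functions that we integrate do not depend on $\Theta$, so we take $\Theta=0$.
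Put $\xi=\log\alpha'$. The subscripts $0$, $1$, $2$ denote values at the times $0$, $\eps$,
$T-\eps$. With $\phi$ as in Lemma \ref{girs}, we have
\begin{equation}\label{Xphi}
e^{-X}=4e^{\xi_0+\phi}=-4e^{\xi_0}(\cot\alpha)'.
\end{equation}
Integrating from $s$ to $t$, and using
$\cot\alpha(s)-\cot\alpha(t)=\frac{\sin(\alpha(t)-\alpha(s))}{\sin\alpha(s)\sin\alpha(t)}$,
gives $Y=\Phi(X)$. We compute the law of $X$ in three steps.

\smallskip

\emph{Step 1.} We claim that under $\widetilde{\mathcal M}_T$, the restriction of $\xi$ to
$[0,T-\eps]$ is distributed as a constant times
\begin{equation}\label{open}
\mathbf 1_{\alpha_2<\pi}\;V_{T-\eps}(\xi)\;\mathcal K_\eps(\pi-\alpha_2;\xi_2,\xi_0)\;\W(d\xi),
\qquad\hbox{where }\alpha(t)=\int_0^te^\xi.
\end{equation}
Under $\W$ on $[0,T]$, write $\xi(t)=\xi_0+b(t)+zt/T$, where $b$ is a Brownian bridge and $z$ is
independent with density $g_T$. Put $A=\int_0^Te^\xi$. For fixed $b$ and $z$ we have
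$d\xi_0=dA/A$. Let $\xi^{A,z}$ be the path determined by $b$, $A$ and $z$. Then $\xi^{\pi,0}$ is
the function $\log\alpha'$ of Definition \ref{defsch}, and
\begin{equation}\label{compare}
|\xi^{A,z}-\xi^{\pi,0}-\log(A/\pi)|\leq|z|\qquad\hbox{on }[0,T].
\end{equation}
Let $\mathcal U_L$ be the set of paths on $[0,T-\eps]$ with $|\xi|\leq L$ and
$\alpha_2\leq\pi-1/L$. Let $F\geq0$ be a bounded measurable function on $C[0,T-\eps]$ that
vanishes outside $\mathcal U_L$. The Markov property and Lemma \ref{kernel} give, for almost every
$(A,z)$ near $(\pi,0)$,
\begin{equation}\label{ae}
\frac{g_T(z)}A\,\E\big[F(\xi^{A,z})V_T(\xi^{A,z})\big]
=\int F(\xi)\,V_{T-\eps}(\xi)\,\mathcal K_\eps(A-\alpha_2;\xi_2,\xi_0+z)\,\W(d\xi).
\end{equation}
The right-hand side is finite and continuous near $(\pi,0)$. Indeed $\W(\mathcal U_L)<\infty$,
and on $\mathcal U_L$ the number $A-\alpha_2$ stays in a compact subset of $(0,\pi)$.

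Suppose that $F$ is continuous. By (\ref{ae}) for the indicator of $\mathcal U_{2L}$, there are
points $(A^*,z^*)$ arbitrarily close to $(\pi,0)$, with $A^*>\pi e^{|z^*|}$, such that
$(\mathbf 1_{\mathcal U_{2L}}V_T)(\xi^{A^*,z^*})$ is integrable. Fix one which is close enough.
By (\ref{compare}), for all $(A,z)$ near $(\pi,0)$ the difference $\xi^{A^*,z^*}-\xi^{A,z}$ is
nonnegative and uniformly small. So a multiple of this integrable variable dominates
$F(\xi^{A,z})V_T(\xi^{A,z})$. The left-hand side of (\ref{ae}) is thus continuous at $(\pi,0)$,
and (\ref{ae}) holds at that point. Since $F$ and $L$ are arbitrary, the claim follows.

\smallskip

\emph{Step 2.} In (\ref{open}), apply Lemma \ref{kernel} on $[0,\eps]$ and Lemma \ref{girs} on
$J$. The triple $(\xi_0,\alpha_1,\xi_1)$ then carries Lebesgue measure, $\phi$ is a Brownian
motion on $J$, and the whole is weighted by
\[ \mathcal K_\eps(\alpha_1;\xi_0,\xi_1)\;\frac{U(\alpha_2,\xi_2)}{U(\alpha_1,\xi_1)}\;
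   \mathcal K_\eps(\pi-\alpha_2;\xi_2,\xi_0)
   =\frac{\psi_\eps(X_1)\,\psi_\eps(X_2)}{\sin^2\alpha_1}\,
   \exp\big(-2e^{\xi_0}(\cot\alpha_1-\cot\alpha_2)\big). \]
By (\ref{Xphi}), the exponential is $\exp(-\frac12\int_Je^{-X})$. For fixed $\xi_0$ and
$\alpha_1$, and before weighting, the path $X=-\phi-\xi_0-\log4$ has law $\W$. Hence under
$\widetilde{\mathcal M}_T$ the triple $(\xi_0,\alpha_1,X)$ is distributed as a constant times the
product measure
\begin{equation}\label{product}
d\xi_0\otimes\frac{d\alpha_1}{\sin^2\alpha_1}\otimes\Q_\eps(dX).
\end{equation}

\smallskip

\emph{Step 3.} Let $\chi_0\geq0$ be a nonzero continuous function with compact support in
$\R\times(0,\pi)$, and put $\chi(\alpha)=\chi_0(\log\alpha'(0),\alpha(\eps)-\alpha(0))$. The
group $\PSL$ acts simply transitively on the triples made of a point of $\R/\pi\Z$, a positive
tangent vector at this point, and a second distinct point. The function $\chi$ is a compactly
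supported function of the triple $(\alpha(0),\alpha'(0),\alpha(\eps))$. By invariance of the Haar
measure, $\int\chi(g\circ\alpha)\,dg$ is a positive finite constant. Apply (\ref{quot}) to
$\chi(\alpha)F(X)$, with $F\geq0$ bounded and continuous. By (\ref{product}), $\E_TF(X)$ is a
constant times $\int F\,d\Q_\eps$, and the case $F=1$ shows that the constant is $1$.
\end{proof}

We can now prove the first theorem of the introduction.

\begin{theo}
If $n\to\infty$ and $2n\lambda^2\to T$, then $Y_n$ converges in law to $Y$ in $C(\Circ^2)$. The
moments $\E\prod_aY_n(s_a,t_a)^{-2\Delta_a}$ converge locally uniformly to those of $Y$, which
are finite.
\end{theo}

\begin{proof} By Propositions \ref{shape}, \ref{rect} and \ref{ident}, $Y_n$ converges in law to
$Y$ in $C(J^2)$, for every $\eps$. The law of $Y_n$ is invariant when both arguments are rotated
by a multiple of $T/2n$. For any $s,t\in\Circ$, one of the points $0$, $T/3$, $2T/3$ is at
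distance at least $T/6$ from both $s$ and $t$. So for small $\eps$, the interiors of three rotated
copies of $J^2$ cover $\Circ^2$, and $Y_n$ is tight in $C(\Circ^2)$. Every subsequential limit has
the law of $Y$ on the dense set $(0,T)^2$, hence on $\Circ^2$.

Consider parameters $(s_a,t_a,\Delta_a)$ that depend on $n$ and converge to admissible values.
Since $Y>0$ off the diagonal, the product $\prod_aY_n(s_a,t_a)^{-2\Delta_a}$ converges in law. It
is bounded in $L^2$, by H\"older's inequality and Proposition \ref{moments}. So its expectation
converges to the expectation of the limit, which is finite.
\end{proof}

\noindent{\it Remark:} In the hyperbolic plane, consider the closed curve whose point at time $t$
has polar angle $2\alpha(t)$ and lies at distance $-\log(2\lambda\alpha'(t))$ from the origin. By
the law of cosines, the distance between its points at times $s\neq t$ is
$2\log(Y(s,t)/\lambda)+o(1)$. On the other hand $\lambda d=2\log(Y_n/\lambda)$. So away from the
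diagonal, $\lambda d$ is a hyperbolic distance up to an additive error that tends to $0$.

\section{Application to the SYK model}\label{sec6}

Consider a word in the letters $H,O_1,\dots,O_r$. For sets of even sizes we have $\gamma_I^2=1$
and $\gamma_I\gamma_{I'}=(-1)^{|I\cap I'|}\gamma_{I'}\gamma_I$. Wick's formula therefore gives the
usual expansion \cite{ES,Cot,BINT}
\begin{equation}\label{wick}
\E\tr(\hbox{word})=\sum_{\mathrm{pairings}}\;\E\prod_{e\sim f}(-1)^{|I_e\cap I_f|}.
\end{equation}
The sum is over the chord diagrams that pair equal letters, and the product is over the pairs of
crossing chords. The sets $I_e\subset\{1,\dots,N\}$ are independent and uniform, and the size of
$I_e$ is the order of the letter of $e$.

We need the terms of (\ref{wick}) for a growing number of chords. They may be exponentially
small, so the usual Poisson approximation, which has an additive error, is not enough. The next
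lemma gives a relative error.

\begin{lem}\label{signs}
Suppose that $p\to\infty$, $p^2\leq N$ and $v=o(p^{1/4})$. Let $\sim$ be the adjacency relation
of a graph with at most $v$ vertices. For each vertex $e$, let $I_e$ be an independent uniform
subset of $\{1,\dots,N\}$ of size $p_e\in[cp,Cp]$. Then, uniformly in the graph and in the sizes,
\[ \E\prod_{e\sim f}(-1)^{|I_e\cap I_f|}=(1+o(1))\,W,\qquad\hbox{where }\
   W=\prod_{e\sim f}e^{-2p_ep_f/N}. \]
\end{lem}

\begin{proof} Let $\kappa_e=p_e/N$. The set $I_e$ is obtained by keeping each element
independently with probability $\kappa_e$, and conditioning on the size. Before conditioning, the
sign is a product of $N$ independent factors, one for each element. By Fourier inversion, the
expectation is
\begin{equation}\label{fourier}
\int F(x)^N\prod_e\frac{u_e(\theta_e)\,d\theta_e}{\int u_e},
\end{equation}
where all integrals are over $[-\pi,\pi]$ and
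\[ u_e(\theta)=(1-\kappa_e+\kappa_ee^{\mathrm i\theta})^Ne^{-\mathrm ip_e\theta},\qquad
   x_e=\frac{\kappa_ee^{\mathrm i\theta_e}}{1-\kappa_e+\kappa_ee^{\mathrm i\theta_e}},\qquad
   F(x)=\sum_S(-1)^{\mathrm{edges}(S)}\prod_{e\in S}x_e\prod_{e\notin S}(1-x_e). \]
Here $S$ runs over the sets of vertices, and $\mathrm{edges}(S)$ is the number of edges inside
$S$.

The polynomial $F$ is multi-affine, and its coefficients of degree $j$ are at most $2^j$ in
absolute value. Its part of degree at most $2$ is $1-2\sum_{e\sim f}x_ex_f$. Since
$x_e=\kappa_ee^{\mathrm i\theta_e}+O(p^2/N^2)$, we get
\[ N\log F(x)=-\frac2N\sum_{e\sim f}p_ep_f\,e^{\mathrm i(\theta_e+\theta_f)}+O(v^3p^3/N^2). \]
The error is $O(v^3/p)=o(1)$. Thus $F(x)^N=We^\zeta$ with
$|\zeta|\leq Cv\sum_e|\theta_e|+o(1)$. As $|e^\zeta-1|\leq e^{|\zeta|}-1$, the quotient of
(\ref{fourier}) by $W$ differs from $1$ by at most
\begin{equation}\label{relerr}
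e^{o(1)}\prod_e\frac{\int|u_e(\theta)|\,e^{Cv|\theta|}\,d\theta}{\int u_e}-1.
\end{equation}
On $[-\pi,\pi]$ we have $|u_e(\theta)|\leq e^{-cp\theta^2}$, and the argument of $u_e(\theta)$ is
$O(p|\theta|^3)$. So the numerator and the denominator of each fraction differ by at most
\[ \int e^{-cp\theta^2}\big(e^{Cv|\theta|}-1+Cp|\theta|^3\big)\,d\theta=O(v/p). \]
The denominator is $2\pi$ times the probability that a binomial variable of mean $p_e$ equals its
mean, so it is at least $cp^{-1/2}$. Each fraction is therefore $1+O(vp^{-1/2})$, and
(\ref{relerr}) tends to $0$ because $v^2=o(p^{1/2})$.
\end{proof}

By Proposition \ref{herm} and the value of $Z(T)$, we have
$\lambda^3\Pi^3Z(T)\sim4\pi\lambda^{3/2}e^{-\pi^2/2\lambda}\,T^{-3/2}e^{2\pi^2/T}$. So the second
theorem of the introduction can be written as follows.

\begin{theo}
Suppose that $N^{12/25}\ll p\ll N^{1/2}$ and $p_a/p\to\Delta_a\in(0,\infty)$. Then, in
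probability,
\[ \mathcal Z\sim e^{T/\lambda^2}\lambda^3\Pi^3Z(T),\qquad
   \mathcal G\sim e^{T/\lambda^2}\lambda^3\Pi^3Z(T)\;\lambda^{2\sum_ap_a/p}\;
   \E_T\prod_aY(s_a,t_a)^{-2\Delta_a}. \]
\end{theo}

\begin{proof} We treat $\mathcal G$. The proof for $\mathcal Z$ is the same, with a single
exponential and no letter $O_a$. Put $\delta_l=\tau_{l+1}-\tau_l$ and expand
\[ \mathcal G=\sum_{m_1,\dots,m_{2r}\geq0}\;\prod_l\frac{(-\beta\delta_l)^{m_l}}{m_l!}\;
   \tr\prod_l\big(O_{a_l}H^{m_l}\big). \]
For fixed $N$ the norms of these matrices have Gaussian tails, so we may take expectations term
by term. Only the terms where $m=\sum_lm_l$ is even contribute, say $m=2n$.

\smallskip

\emph{Reduction to chord diagrams.} Each term of (\ref{wick}) has modulus at most $1$. So a given
$n$ contributes to $\E\,\mathcal G$ at most
\[ \frac{(\beta T)^{2n}}{(2n)!}\,(2n-1)!!=\frac{(\beta^2T^2/2)^n}{n!}. \]
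This is at most $2^{-n}$ when $n>n_0=\lceil3\beta^2T^2\rceil$. The number $n_0$ is of order
$\lambda^{-3}$, that is $N^3/p^6$. The hypothesis $p\gg N^{12/25}$ says exactly that
$n_0=o(p^{1/4})$, so Lemma \ref{signs} applies for $n\leq n_0$. It gives a factor $q$ to a crossing
of two $H$-chords, and a factor $q^{p_a/p}$ to a crossing of an $H$-chord with the $O_a$-chord. The
crossings among the $O$-chords give $1+o(1)$ in total.

Let $d_a$ be the distance, in the diagram $\omega$ of the $H$-chords, between the two gaps that
hold the letters $O_a$. All the approximating terms are positive, and they obey the same bound for
$n>n_0$. Hence $\E\,\mathcal G=(1+o(1))\Sigma+o(1)$, where
\[ \Sigma=\sum_{m_1,\dots,m_{2r}}\;\prod_l\frac{(\beta\delta_l)^{m_l}}{m_l!}\;
   \sum_\omega q^{\cro(\omega)+\sum_ad_ap_a/p}. \]

\smallskip

\emph{The mean.} We have $\beta^m(1-q)^{-m/2}=2^{-m}\lambda^{-2m}$. By Proposition \ref{hist},
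$e^{-T/\lambda^2}\Sigma$ is the average of
\begin{equation}\label{integrand}
2^{-m}\Psi_m(0)\;\E\prod_aq^{d_ap_a/p}
\end{equation}
over independent Poisson variables $m_l$ of means $\delta_l/\lambda^2$. The expectation in
(\ref{integrand}) is over the random diagram of Theorem \ref{main} with $m/2$ chords. The quantity
(\ref{integrand}) lies in $[0,1]$, and it is $0$ for odd $m$.

The probability that $|m_l\lambda^2-\delta_l|>\lambda^{1/4}$ for some $l$ is
$O(\exp(-c\lambda^{-3/2}))$. This is negligible compared with $\Pi^3$ times any power of
$\lambda$. Outside this event, $m\lambda^2\to T$, and the rescaled position of the $l$th inserted
letter tends to $\tau_l$. Recall that $q^d=\lambda^2Y_n^{-2}$. By (\ref{part}) and Theorem
\ref{main}, for even $m$ the quantity (\ref{integrand}) is then
\[ (1+o(1))\;2\lambda^3\Pi^3Z(T)\;\lambda^{2\sum_ap_a/p}\;\E_T\prod_aY(s_a,t_a)^{-2\Delta_a}. \]
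The error is uniform, since these two results hold along arbitrary sequences. The probability that
$m$ is even tends to $1/2$. So $\E\,\mathcal G$ has the announced asymptotics, and in particular
it tends to infinity.

\smallskip

\emph{The variance.} By Wick's formula, the covariance of the traces of two words is a sum over
the pairings that have at least one chord joining the two words. The trace of a product of
matrices $\gamma_I$ vanishes unless the symmetric difference of the sets is empty. For the first
word, this condition determines the set of one joining chord from the other sets. Its probability
is at most $\max_e\binom N{p_e}^{-1}\leq e^{-cp}$, and this bounds each term. If the words contain
$m$ and $m'$ letters $H$, there are at most $3^r(m+m'-1)!!$ pairings. Therefore
\[ \E|\mathcal G-\E\,\mathcal G|^2\leq3^re^{-cp}\sum_{m+m'\ \mathrm{even}}
   \frac{(\beta T)^{m+m'}}{m!\,m'!}\,(m+m'-1)!!=3^re^{-cp+2\beta^2T^2}. \]
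This tends to $0$ because $\beta^2=o(p^{1/4})$. Hence $\mathcal G/\E\,\mathcal G\to1$ in
probability.
\end{proof}

\section*{Appendix}

This appendix contains the proof of Theorem \ref{micro}. With $q=M/(M+n)$ we have
$nq/(1-q)=M$, $\lambda\sim n/M$ and $2n\lambda^2\to T$. Let $\PP$ be the law of Theorem
\ref{main}. The uniform law on the diagrams with $M$ crossings is $\PP(\,\cdot\mid\cro=M)$, and it
is invariant under rotation. In view of the proof of Theorem \ref{main}, it is enough to show that
under this conditional law $X_n$ still converges to $\Q_\eps$, and
$\sup_{J^2}|Y_n-\Phi(X_n)|$ still tends to $0$ in probability. Put $\sigma_n=\sqrt n/\lambda$ and
$\mu=\pi^2/\sqrt{2T}$.

\begin{lem}\label{clt}
Under $\PP$, the variable $(\cro-M)/\sigma_n$ converges in law to a Gaussian variable of mean
$-\mu$ and variance $1$.
\end{lem}

\begin{proof} For $u\in\R$, let $\lambda'=\lambda-u/\sigma_n$. We also have $2n\lambda'^2\to T$.
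Proposition \ref{hist}, (\ref{part}) and the asymptotics of $\Pi$ give
\[ \E\,e^{u(\cro-M)/\sigma_n}\sim e^{-uM/\sigma_n}
   \Big(\frac{1-e^{-\lambda}}{1-e^{-\lambda'}}\Big)^n\,
   \exp\Big(-\frac{\pi^2}2\Big(\frac1{\lambda'}-\frac1\lambda\Big)\Big). \]
By Taylor's formula, the product of the first two factors tends to $e^{u^2/2}$. The last factor
tends to $e^{-\mu u}$.
\end{proof}

Given the shape, $\cro=\sum_jc_j$ is a sum of independent truncated geometric variables. Call a
closing point $j$ \emph{high} if $\lambda h_{j-1}\geq1/4$. The variables $\lambda c_j$ have bounded
third moments. Their variance is bounded below at high points, and it tends to $1$ when
$\lambda h_{j-1}\to\infty$.

Sums of the $c_j$ have log-concave distributions. For such distributions, a central limit theorem
with variance tending to infinity implies the uniform local limit theorem \cite{Be}. Together with
Lyapunov's theorem, applied along arbitrary sequences of shapes, this gives two facts.
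\begin{enumerate}
\item[(a)] For fixed $\eta>0$, a sum of the $c_j$ over at least $\eta n$ high points takes any
given value with probability $O(1/\sigma_n)$, uniformly in the shape.
\item[(b)] Let $e_n=\E[\cro\mid\hbox{shape}]$. Then, in probability,
\[ \sup_l\big|\sigma_n\PP(\cro=l\mid\hbox{shape})-g_1((l-e_n)/\sigma_n)\big|\longrightarrow0. \]
\end{enumerate}
For (b) we also use Proposition \ref{shape}. It shows that the proportion of closing points with
$\lambda h_{j-1}<\log(1/\lambda)$ tends to $0$ in probability, so that the conditional variance of
$\cro$ is equivalent to $\sigma_n^2$.

\begin{lem}\label{density}
The variable $D_n=\sigma_n\PP(\cro=M\mid\hbox{shape})$ is bounded, and it converges in probability
to $g_1(\mu)$.
\end{lem}

\begin{proof} By (b), the characteristic function of $(\cro-M)/\sigma_n$ at $u$ equals
$e^{-u^2/2}\,\E\,e^{\mathrm iu(e_n-M)/\sigma_n}+o(1)$. Comparing with Lemma \ref{clt}, we see that
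$(e_n-M)/\sigma_n\to-\mu$ in probability. Then (b) gives the convergence.

If the shape has at least $n/4$ high points, $D_n$ is bounded by (a). Otherwise, the other points
contribute at most $n/4$ to $\lambda\cro$, while $\lambda M\sim n$. We have
$\E\,e^{\lambda c_j/2}\leq1+q^{1/2}\leq2$, so Markov's inequality gives
$D_n\leq\sigma_n2^{n/4}e^{-(3/8-o(1))n}$. This tends to $0$.
\end{proof}

The density of the law of the shape under $\PP(\,\cdot\mid\cro=M)$, with respect to its law under
$\PP$, is $D_n/\E D_n$. By Lemma \ref{density} it tends to $1$ in $L^1$. So Proposition \ref{shape}
holds for the conditional law. We also get $\PP(\cro=M)\sim g_1(\mu)/\sigma_n$.

Now fix $L$, and a shape with $|X_n|\leq L$ on $[\eps/2,T-\eps/2]$. Given the shape, the event that
$\sup_{J^2}|Y_n-\Phi(X_n)|$ exceeds a fixed positive number depends only on the $c_j$ with $j>m$.
Its probability is $o(1)$ by Proposition \ref{rect}. The closing points in $(m/2+1,m]$ are high,
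and there are at least $cn$ of them, since the height varies by $o(n)$ on this interval. Their
variables $c_j$ are independent of all the others. By (a), the probability that the event occurs
together with $\cro=M$ is $o(1/\sigma_n)$, uniformly in such shapes. We divide by $\PP(\cro=M)$ and
let $L\to\infty$. This shows that $\sup_{J^2}|Y_n-\Phi(X_n)|\to0$ in probability under the
conditional law, and Theorem \ref{micro} is proved.

\end{document}
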